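\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\hocolim}{\operatorname{hocolim}}
\newcommand{\mx}[1]{\begin{pmatrix}#1\end{pmatrix}}

\title[Clean plumbings and formality]{The wrapped Fukaya category of clean plumbings, and formality in dimension four}
\author{Claude}
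\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an explicit formula for the wrapped Fukaya category of a plumbing of cotangent bundles along a clean intersection. The cores need not be orientable, and the dimension, normal bundle, grading structure, background class and coefficient ring are arbitrary. The result is a semifree dg category with finitely many generators. For transverse plumbings of oriented manifolds it reduces to the formula of Karabas and Lee. We then compute cohomology in the transverse case. In dimension four, the category is formal for every connected plumbing of closed surfaces outside two explicit families. This proves the conjecture of Kaplan and Schedler that the dg multiplicative preprojective algebra of every connected non-Dynkin quiver has cohomology only in degree zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

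The wrapped Fukaya category of a Weinstein manifold is hard to compute from its definition. By the work of Ganatra, Pardon and Shende \cite{GPS2}, it can be assembled from the categories of smaller pieces. Plumbings of cotangent bundles are natural examples for this method, since their skeleta are built from smooth Lagrangians meeting in a standard way.

Karabas and Lee \cite[Theorems 1.1 and 6.5]{KL} carried out the computation for plumbings of oriented manifolds of dimension $n\geq2$ at transverse points, with the standard background class. Their answer is a semifree dg category built from chains on the loop spaces of the punctured cores, two morphisms for each intersection point, and one further morphism for each core.

We strengthen their theorem in two directions. First, we allow clean intersections of any positive codimension, and we drop the restrictions on orientability, dimension and background class. Second, in the transverse case we pass from the dg category to its cohomology.

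Let $M$ be a compact $n$-manifold, possibly disconnected. Let $\nu$ be the disk bundle of a vector bundle of positive rank over a closed manifold $Z$, and let $j_1,j_2\colon\nu\to M$ be disjoint embeddings of codimension zero. The skeleton of the associated plumbing $P$ is $M$ with $j_1(Z)$ and $j_2(Z)$ identified. Put $S=\partial\nu$, and let $M^\circ$ be the closure of $M\setminus(j_1\nu\cup j_2\nu)$.

The input of our formula is topological. It is a \emph{model} of the maps $M^\circ\leftleftarrows S\subset\nu$ (Definition \ref{dfn:model}). This consists of semifree dg categories $\cB$ and $\cS\subset\cD$ representing twisted chains on the path spaces of $M^\circ$, $S$ and $\nu$, and dg functors $\phi_1,\phi_2\colon\cS\to\cB$ representing $j_1,j_2$. The categories $\cS$ and $\cD$ have the same objects. Cell decompositions give finite models.

\begin{thm}[Theorems \ref{thm:clean} and \ref{thm:small}]\label{thm:intro-clean}
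Let $P$ be a clean plumbing with any grading structure and background class, and let the coefficient ring $k$ be any commutative ring. For every model, $\cW(P)$ is pretriangulated equivalent to the following semifree dg category $\cP$.
\begin{enumerate}[label=(\roman*)]
\item \emph{Objects:} those of $\cB$.
\item \emph{Generating morphisms:} those of $\cB$, and the entries named $x,y,h$ of the following matrices:
\[
X_p=\mx{0&0\\x_p&0},\qquad F(s)=\mx{\phi_1s&0\\x_s&\phi_2s},\qquad F(g)=\mx{h^1_g&y_g\\x_g&h^2_g}.
\]
Here $p$ runs over the objects of $\cS$, $s$ over the generators of $\cS$, and $g$ over the remaining generators of $\cD$. The matrix $X_p$ acts on $\phi_1p\oplus\phi_2p$. For a generator $f\colon p\to p'$ of $\cD$, the matrix $F(f)$ maps $\phi_1p\oplus\phi_2p$ to $\phi_1p'\oplus\phi_2p'$.
\item \emph{Degrees:} $|x_p|=1$, and every entry of $F(f)$ has degree $|f|$.
\item \emph{Differentials:} $dx_p=0$ and, entry by entry,
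\begin{equation}\label{eq:main}
dF(f)=F(df)-X_{p'}F(f)+(-1)^{|f|}F(f)X_p,
\end{equation}
where $F$ is extended to $\cD$ linearly and multiplicatively.
\end{enumerate}
If $Z$ has codimension at least two, the generators outside $\cB$ can be reduced to four for each cell of $Z$.
\end{thm}

When $Z$ is finite, this recovers the theorem of Karabas and Lee (Example \ref{exa:points}). Example \ref{exa:knots} writes out the answer for plumbings of $3$-manifolds along arbitrary framed knots.

Now suppose that $Z$ is finite. The plumbing is then described by a quiver $Q$, with a vertex $v$ for each component $M_v$ of $M$ and an arrow for each point of $Z$. Let $L_v$ be the cocore dual to $M_v$.

\begin{thm}[Theorems \ref{thm:four} and \ref{thm:higher}]\label{thm:intro-formal}
Let $P$ be a connected transverse plumbing of closed $n$-manifolds, with any grading structure and background class.
\begin{enumerate}
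\item Let $n=2$. Suppose that $P$ is neither a plumbing of spheres along an $ADE$ tree nor a chain of spheres, possibly empty, with one $\mathbb{RP}^2$ attached at an end. Then, over any commutative ring, the endomorphism algebra of $\bigoplus L_v$ is formal. Its cohomology is the algebra $\Lambda$ of Definition \ref{dfn:algebra}, which lies in degree zero for the standard grading. In each excluded case, there is rational cohomology in a negative degree for the standard grading and background class.
\item Let $n\geq3$, let $k$ be a field, and suppose that $Q$ is not Dynkin. Then $\bigoplus_{v,w}HW^*(L_v,L_w)$ is obtained from the twisted loop space homologies of the $M_v\setminus\mathrm{pt}$ by adjoining two generators for each arrow and imposing one relation for each vertex.
\end{enumerate}
\end{thm}

We prove part (1) algebraically, with an arbitrary parameter at each vertex. This gives the following consequence for the multiplicative preprojective algebras $\Lambda^q(Q)$ of Crawley-Boevey and Shaw \cite{CBS}.

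\begin{cor}\label{cor:KS}
Let $Q$ be a connected non-Dynkin quiver. For every field and every $q$, the dg multiplicative preprojective algebra is quasi-isomorphic to $\Lambda^q(Q)$. The algebra $\Lambda^q(Q)$ is $2$-Calabi--Yau, and the family is flat over $\Z[q_v^{\pm1}]$.
\end{cor}

The first assertion is Conjecture 1.3 of Kaplan and Schedler \cite{KS}. The others are part of their Conjecture 1.1. We do not address the rest of that conjecture, which concerns primeness and the center.

We end with a comparison to earlier work. Clean plumbings appear in \cite[Appendix A]{Abo11}, where Abouzaid computes the Floer algebra of the two compact cores. Their wrapped Fukaya category is mentioned as work in progress in \cite{KL21}. It has been computed for two $3$-spheres plumbed along unknots by Asplund and Li \cite{AL}, and for certain circle plumbings of lens spaces by Xie and Li \cite{XL}. Transverse cases preceding \cite{KL} are in \cite{EL17,EL19,Asp}. Our geometric decomposition is a fiberwise version of the one in \cite[Lemma 6.2]{GPS3} and \cite[Section 4]{KL}. The new step is the matrix presentation, which does not require the normal bundle to be trivial.

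The formality conjecture was proved in \cite{KS} for quivers containing a cycle. Lekili \cite{Lek} recently proved it for extended Dynkin quivers, using Floer theory near Kodaira fibers. Corollary \ref{cor:KS} includes the remaining case of wild trees, and its proof is independent of both arguments. We show that a failure of formality produces a nonzero finite-dimensional projective module, and that such a module forces the Cartan form to be positive definite. The first step is analogous to the classical fact that a two-dimensional Poincar\'e complex with infinite fundamental group is aspherical. The second uses the reflection functors of \cite{CBS}.

\section{Preliminaries}

\subsection{Dg categories}
We work over a commutative ring $k$ and compose morphisms from right to left. A \emph{semifree extension} freely adjoins an ordered set of morphisms, each with differential expressed in earlier ones. We write $\Tw\,\cC$ for the category of twisted complexes, and $\simeq$ for pretriangulated equivalence unless stated otherwise. Homotopy colimits refer to these equivalences.

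We allow formal shifts of objects. Thus a functor may send an object to a shifted object, and adjoining a morphism between shifted objects means adjoining a morphism of the corresponding degree between the unshifted ones.

We use three standard facts.
\begin{enumerate}[label=(D\arabic*)]
\item Let $\cS\subset\cD$ be a semifree extension of semifree categories, and let $\cS\to\cE$ be a dg functor. If the morphism complexes of $\cE$ are K-flat over $k$, the strict pushout is the homotopy pushout. Moreover, adjoining generators preserves quasi-equivalences between such categories $\cE$.
\item Dg localization commutes with homotopy colimits. A closed morphism of degree zero in a semifree category can be inverted by adjoining four generators of degrees $0,-1,-1,-2$ \cite[Proposition 2.4]{KL}.
\item Suppose $\cE\langle b,a\rangle$ is a semifree extension of a semifree category with $da=b+r$ and $r\in\cE$. Then the retraction $a\mapsto0$, $b\mapsto-r$ is a quasi-equivalence \cite[Propositions 2.10 and 2.11]{KL}.
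\end{enumerate}
For (D1), adjoin one generator and filter by the number of its occurrences. The graded pieces are tensor products of morphism complexes of $\cE$, which gives the second assertion. We may therefore replace $\cE$ by a semifree resolution, and then \cite[Remark 2.9]{KL} applies. The flatness condition holds for every full subcategory of the twisted complexes over a semifree category.

\subsection{Symplectic topology}\label{sec:symplectic}
By \emph{brane data} we mean a grading structure together with a background class. The following results hold for any brane data.

\begin{thm}[{\cite[Theorems 1.5, 1.28, 1.35 and Example 1.36]{GPS2}}]\label{thm:gps}
\mbox{}
\begin{enumerate}
\item If two Weinstein sectors $W_1,W_2$ are glued along a hypersurface with neighborhood $W_0\times T^*[0,1]$, where $W_0$ is Weinstein, then
\[\cW(W_1\cup W_2)\simeq\hocolim\big(\cW(W_1)\leftarrow\cW(W_0)\to\cW(W_2)\big).\]
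\item The product of Lagrangians defines a fully faithful functor $\cW(W)\otimes\cW(W')\to\cW(W\times W')$, compatible with inclusions of sectors.
\item Let $X$ be a compact manifold. The categories $\cW(T^*U)\simeq\Tw\,k$, for small balls $U\subset X$, form a local system $\tau$ of categories, and
\[\cW(T^*X)\simeq\Omega^\tau(X):=\hocolim_X\tau,\]
compatibly with inclusions of boundary components.
\end{enumerate}
\end{thm}

For the standard brane data on $T^*X$, the system $\tau$ is trivial and $\Omega^\tau(X)$ is the category of chains on path spaces of $X$; see \cite{Abo12} and \cite[Theorem 2.17]{KL}. Changing the data by classes in $H^1(X;\Z)$ and $H^2(X;\Z/2)$ twists $\tau$ by the corresponding shifts and signs.

As $\Omega^\tau$ preserves homotopy pushouts, it can be computed cell by cell, in the manner of Adams and Hilton \cite{AH}. Trivialize $\tau$ over each cell. A $0$-cell contributes an object. A $1$-cell contributes a closed morphism, which is then inverted using (D2). An $m$-cell with $m\geq2$ contributes a generator of degree $1-m$. Its differential is $z-1$ if $m=2$ and $z$ if $m\geq3$, where $z$ is the image under the attaching map of the generator of $C_{-*}(\Omega S^{m-1})$.

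\section{Clean plumbing spaces}

\subsection{Plumbing data and plumbing sector}

\begin{dfn}
\emph{Clean plumbing data} of dimension $n\geq1$ consist of:
\begin{itemize}
\item a compact $n$-manifold $M$, possibly disconnected, non-orientable or with boundary;
\item a Euclidean vector bundle $N$ over a closed manifold $Z$, whose rank $c\geq1$ may depend on the component and satisfies $c+\dim Z=n$;
\item embeddings $j_1,j_2$ of the disk bundle $\nu\subset N$ into the interior of $M$, with disjoint images.
\end{itemize}
\end{dfn}

Let $\mathfrak f$ be the unit conormal bundle of $Z\subset\nu$. The metric identifies it with $S=\partial\nu$. The \emph{plumbing sector} $\Pi(N)$ is the sector associated with the stopped sector $(T^*\nu,\mathfrak f)$. Its symplectic boundary consists of two copies of $T^*S$, one from $\partial\nu$ and one from $\mathfrak f$.

\begin{dfn}
The \emph{clean plumbing} $P$ is obtained by gluing $\Pi(N)$ to $T^*M^\circ$ along these two copies of $T^*S$, using $j_1$ and $j_2$ respectively.
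\end{dfn}

The skeleton of $\Pi(N)$ is the union of the zero section and the conormal bundle of $Z$. These are two copies of $\nu$ meeting cleanly along $Z$, which is the local model of \cite[Appendix A]{Abo11}. For finite $Z$ we obtain the plumbings of \cite[Section 3]{KL}. Self-plumbings are allowed. As in those references, the two branches along $Z$ are globally distinguished, and there are no triple points.

\subsection{A homotopy colimit diagram}

Let $Y_3$ be the sector associated with $T^*[0,1]$ with one stop. It is a disk with three boundary arcs. Let $\cK$ be the semifree category with objects $K_1,K_2$ and one closed generator $\kappa\colon K_1\to K_2$ of degree $1$. Then $\cW(Y_3)\simeq\cK$; see \cite[Proposition 4.1]{KL}. With suitable gradings, the arcs at the ends $1$ and $0$ of the interval are $K_1$ and the twisted complex $K_0=(K_1\oplus K_2,\kappa)$, and the arc at the stop is $K_2$.

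\begin{lem}\label{lem:decomposition}
Up to deformation, $P$ is obtained by gluing $T^*S\times Y_3$ to $T^*M^\circ\sqcup T^*\nu$. The ends $K_1,K_2,K_0$ are attached along $j_1|_S$, $j_2|_S$ and $S\subset\nu$, respectively.
\end{lem}

\begin{proof}
Give $\nu$ a connection metric. The geodesic flow moves $\mathfrak f$, with its ribbon, to the outward unit conormal of the sphere bundle of radius $1/2$. It respects the identifications with $S$. Now cut $\nu$ along the sphere bundle of radius $1/4$. The inner piece gives $T^*\nu$, and the outer piece, with its stop, gives $T^*S\times Y_3$.
\end{proof}

Fix brane data on $P$. Since $Y_3$ is contractible, their restriction to $T^*S\times Y_3$ is pulled back from $T^*S$. The gluings and the chosen gradings of the $K_i$ therefore give functors
\begin{equation}\label{eq:three}
\Omega^\tau(M^\circ)\leftleftarrows\Omega^\tau(S)\to\Omega^\tau(\nu).
\end{equation}
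Gluing the standard brane data of the cotangent bundles gives the \emph{standard} brane data on $P$. For these, $\tau$ is trivial and the functors are induced by the inclusions. We normalize the gluing so that the first one is followed by the shift $[1]$. All other data arise by twisting with $H^1(P;\Z)$ and $H^2(P;\Z/2)$.

\begin{dfn}\label{dfn:model}
A \emph{model} is a diagram of semifree dg categories $\cB\leftleftarrows\cS\subset\cD$ equivalent to \eqref{eq:three}, where $\cS\subset\cD$ is a semifree extension with no new objects. The two functors to $\cB$ are denoted by $\phi_1,\phi_2$.
\end{dfn}

Finite models exist by Section \ref{sec:symplectic}. Indeed, since $c\geq1$, the pair $(\nu,S)$ is homotopy equivalent to a finite CW pair with no relative $0$-cells. The $\phi_i$ can be taken to be strict functors because $\cS$ is cofibrant.

\begin{prp}\label{prp:diagram}
For any model,
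\begin{equation}\label{eq:hocolim}
\cW(P)\simeq\hocolim\big(\cB\amalg\cD\leftarrow\cS\amalg\cS\amalg\cS\to\Tw(\cS\otimes\cK)\big).
\end{equation}
The left arrow consists of $\phi_1,\phi_2$ and the inclusion. The right arrow consists of the functors $-\otimes K_1$, $-\otimes K_2$ and $-\otimes K_0$.
\end{prp}

\begin{proof}
Apply Theorem \ref{thm:gps}(1) to Lemma \ref{lem:decomposition}. The cocores and linking disks of $T^*S\times Y_3$ are products of cotangent fibers with arcs, and they generate by \cite[Theorem 1.13]{GPS2}. Hence Theorem \ref{thm:gps}(2) gives $\cW(T^*S\times Y_3)\simeq\cW(T^*S)\otimes\cK$ and identifies the three functors. Theorem \ref{thm:gps}(3) finishes the proof.
\end{proof}

\section{Wrapped Fukaya category of clean plumbings}

\subsection{A formula for general plumbing spaces}

The next proposition is purely algebraic.

\begin{prp}\label{prp:matrix}
Let $\cB\leftleftarrows\cS\subset\cD$ be any diagram of semifree categories in which $\cS\subset\cD$ is a semifree extension with no new objects. Then items \textup{(i)--(iv)} of Theorem \ref{thm:intro-clean} define a semifree dg category $\cP$, and $\cP$ is the homotopy colimit in \eqref{eq:hocolim}.
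\end{prp}

\begin{proof}
\emph{The differential.} Put $F(p)=(\phi_1p\oplus\phi_2p,X_p)$. As $dX_p=0$ and $X_p^2=0$, this is a twisted complex. The differential on matrices $G\colon F(p)\to F(p')$ is the derivation
\[DG=dG+X_{p'}G-(-1)^{|G|}GX_p,\]
and $D^2G=d^2G$. Equation \eqref{eq:main} says $DF(f)=F(df)$.

On $\cS$, the functor $F$ is lower triangular with diagonal $(\phi_1,\phi_2)$. So for a generator $s$ of $\cS$, three entries of \eqref{eq:main} hold automatically and the fourth defines $dx_s$. For the other generators $g$, the equation defines the differentials of all four entries. By induction on the generators, $d^2F(f)=DF(df)=F(d^2f)=0$. Ordering the entries of each $F(g)$ as $y_g,h^1_g,h^2_g,x_g$ shows that $\cP$ is semifree. By construction, $F\colon\cD\to\Tw\,\cP$ is a dg functor.

\emph{Gluing $\cB$.} Let $\cC$ be the category given by the same recipe when $\cD=\cS$, $\cB=\cS\amalg\cS$, and the $\phi_i$ are the two inclusions $s\mapsto s_i$. Its new generators are $x_p$ and $x_s$, with
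\[dx_s=F(ds)_{21}-x_{p'}s_1+(-1)^{|s|}s_2x_p .\]
The entry $F(ds)_{21}$ lies in the bimodule generated by the $x_{s'}$, for generators $s'$ of $\cS$. Hence
\[s_i\mapsto s\otimes1_{K_i},\qquad x_p\mapsto1_p\otimes\kappa,\qquad x_s\mapsto0\]
defines a dg functor $\cC\to\cS\otimes\cK$.

This functor is a quasi-equivalence. It is enough to check morphisms from the first copy of $\cS$ to the second. Let $R$ be the span of the identities of $\cS$, and $V$ the span of its generators. Up to shift and signs, these morphisms form the cone of
\[\cS\otimes_RV\otimes_R\cS\to\cS\otimes_R\cS,\qquad s\mapsto s\otimes1-1\otimes s.\]
Since $\cS$ is free as a graded category, this map is injective with cokernel $\cS$, as required.

The quasi-equivalence carries $F\colon\cS\to\Tw\,\cC$ to $-\otimes K_0$, and $\cS\amalg\cS\subset\cC$ is a semifree extension. By (D1), gluing $\cB$ to $\cS\otimes\cK$ along the first two copies of $\cS$ gives $\cE=\cB\langle x_p,x_s\rangle$. The third copy of $\cS$ maps to $\Tw\,\cE$ by $F$.

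\emph{Gluing $\cD$.} Let $\cE^+\subset\Tw\,\cE$ be the full subcategory on the objects of $\cE$ and the $F(p)$. By (D1), the remaining homotopy pushout freely adjoins to $\cE^+$ a morphism $F(g)\colon F(p)\to F(p')$ with $DF(g)=F(dg)$, for each remaining generator $g$ of $\cD$.

In the underlying graded category of $\cE^+$, the object $F(p)$ is the direct sum $\phi_1p\oplus\phi_2p$. Freely adjoining a morphism between direct sums is the same as freely adjoining its matrix entries. The pushout is therefore the full subcategory of $\Tw\,\cP$ on the objects of $\cP$ and the $F(p)$, and this is pretriangulated equivalent to $\cP$.
\end{proof}

Propositions \ref{prp:diagram} and \ref{prp:matrix} together give the formula.

\begin{thm}\label{thm:clean}
For any clean plumbing, any brane data and any model, $\cW(P)\simeq\cP$.
\end{thm}

The generators which only serve to invert the $1$-cells of $S$ can be ignored.

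\begin{lem}\label{lem:inverse}
In Proposition \ref{prp:matrix}, let $a$ be a closed generator of $\cS$. Suppose that $\phi_1,\phi_2$ extend to $\cS[a^{-1}]$. Then replacing $\cS\subset\cD$ by $\cS[a^{-1}]\subset\cD[a^{-1}]$ enlarges $\cP$ by a quasi-equivalence.
\end{lem}

\begin{proof}
The category $\cS[a^{-1}]\otimes\cK$ is the localization of $\cS\otimes\cK$ at $a\otimes1_{K_1}$ and $a\otimes1_{K_2}$. By (D2), the new homotopy colimit is the localization of the old one at $\phi_1a$, $\phi_2a$ and $F(a)$. The first two are already invertible up to homotopy. So is $F(a)$, because it is triangular with those diagonal entries.
\end{proof}

\subsection{A smaller presentation}

\begin{thm}\label{thm:small}
Assume $c\geq2$ on every component, and fix a finite CW structure on $Z$. Then $\cW(P)$ is equivalent to a semifree extension of $\cB$ by four generators $x_\sigma,y_\sigma,h^1_\sigma,h^2_\sigma$ for each cell $\sigma$. With the conventions of Theorem \ref{thm:intro-clean}, their degrees are
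\[|x_\sigma|=1-\dim\sigma,\qquad |y_\sigma|=|h^1_\sigma|=|h^2_\sigma|=1-c-\dim\sigma.\]
\end{thm}

\begin{proof}
We build $\cS\subset\cD$ over one cell of $Z$ at a time. Trivialize $N$ over the next cell $\sigma$, and write $S^{c-1}=e^0\cup e^{c-1}$. The sphere bundle gains the cells $\sigma\times e^0$ and $\sigma\times e^{c-1}$.

The first cell contributes an object or a generator $a$ to both categories, which is inverted if $\dim\sigma=1$. Call the resulting pair $\cS'\subset\cD'$. The category $\cD'$ already represents the enlarged disk bundle, since that bundle deformation retracts onto the previous one together with $\sigma\times e^0$.

The second cell contributes a generator $s\colon p\to p'$ of degree $2-c-\dim\sigma$. The inclusion of the sphere bundle is represented by an extension $\cS'\langle s\rangle\to\cD'$ of the inclusion $\cS'\subset\cD'$, say $s\mapsto w$. By (D3), we can use instead the semifree extension
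\[\cS'\langle s\rangle\subset\cD'\langle s,g\rangle,\qquad dg=s-w.\]
If $\sigma\times e^{c-1}$ is a $1$-cell, we also invert $s$ on both sides. After treating all cells, we choose $\phi_1,\phi_2$.

Now simplify $\cP$ in the same order. By Lemma \ref{lem:inverse}, the generators coming from inverses form quasi-equivalent semifree extensions. These admit retractions, because every dg category is fibrant. The other generators coming from $\sigma$ are $x_a,y_g,h^1_g,h^2_g,x_s,x_g$. By \eqref{eq:main}, the differentials of the first four involve neither $x_s$ nor $x_g$, while
\[dx_g=x_s-F(w)_{21}-x_{p'}h^1_g+(-1)^{|g|}h^2_gx_p.\]
So (D3) cancels $x_s$ against $x_g$. At each stage we substitute the retractions into the differentials of all later generators, which is allowed by (D1). The four remaining generators have the stated degrees.
\end{proof}

\subsection{Examples}

\begin{exa}[Transverse points]\label{exa:points}
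Consider an isolated point of $Z$, with $n\geq2$. Take $\cS=k\langle z\rangle$ with $|z|=2-n$, and $\cD=\cS\langle g\rangle$, where $dg=z$ for $n\geq3$ and $dg=z-1$ for $n=2$. Put $z_i=\phi_iz$. After cancelling $x_z$ against $x_g$, we are left with closed generators $x,y$ and with $h^1,h^2$, where
\begin{align*}
dh^1&=z_1-(-1)^nyx,& dh^2&=z_2-xy &&(n\geq3),\\
dh^1&=z_1-1-yx,& dh^2&=z_2-1-xy &&(n=2).
\end{align*}
These are the identifications of \cite[Remarks 4.4 and 4.7]{KL}, in the normalization $|x|=1$.

We may present the component of $\cB$ at $v$ by a model of $M_v\setminus\mathrm{pt}$, one generator $z_i$ for each puncture, and one generator $h_v$ for the relation among the boundary spheres. Cancelling the $z_i$ against the $h^i$ gives the formulas of \cite[Theorems 6.3 and 6.5]{KL}. For $n\geq3$ and any brane data, the result has the form
\begin{equation}\label{eq:transverse}
dh_v=\eta_v+\mu_v,\qquad \mu_v=\sum_{e=v\to\bullet}\pm y_ex_e+\sum_{e=\bullet\to v}\pm x_ey_e,
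\end{equation}
where $\eta_v$ is the class of the boundary sphere in $\Omega^\tau(M_v\setminus\mathrm{pt})$.
\end{exa}

\begin{exa}[Knots]\label{exa:knots}
Let $n=3$, $Z=S^1$, and let $N$ be trivial. Use the standard brane data. Take $\cS=k\langle\mu,\lambda,t\rangle$ with $dt=\mu\lambda-\lambda\mu$, and $\cD=\cS\langle g,f\rangle$ with $dg=\mu-1$ and $df=t-g\lambda+\lambda g$. The inverses of $\mu$ and $\lambda$ are omitted by Lemma \ref{lem:inverse}. Write $\mu_i,\lambda_i,t_i$ for the images under $\phi_i$, so that $\mu_i$ and $\lambda_i$ are the meridians and longitudes of the two framed knots. Then $\cW(P)$ is the extension of $\cB$ by eight generators, with $dx=dy=0$ and
\begin{align*}
dx'&=\lambda_2x-x\lambda_1,& dy'&=\lambda_1y-y\lambda_2,\\
dh_1&=\mu_1-1-yx,& dh_1'&=t_1+\lambda_1h_1-h_1\lambda_1-yx'+y'x,\\
dh_2&=\mu_2-1-xy,& dh_2'&=t_2+\lambda_2h_2-h_2\lambda_2+x'y-xy'.
\end{align*}
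Here $|x|=1$, $|x'|=0$, $|y|=|h_i|=-1$ and $|y'|=|h_i'|=-2$. The family studied in \cite{AL} is the case of two unknots in $3$-spheres.
\end{exa}

\section{Wrapped Floer cohomology of transverse plumbings}

\subsection{Plumbings of surfaces}

Fix a finite connected quiver $Q$, and for each vertex $v$ a closed connected surface $M_v$ and a unit $q_v\in k$. Let $R=\bigoplus_vk1_v$. Let $A$ be the path algebra over $R$ with the following generators:
\begin{itemize}
\item $x_e\colon v\to w$ and $y_e\colon w\to v$ for each arrow $e=v\to w$;
\item $2-\chi(M_v)$ \emph{surface generators} $v\to v$ for each vertex $v$.
\end{itemize}
Let $V$ be the $R$-bimodule spanned by the generators. Let $B$ be obtained from $A$ by inverting the surface generators and all $1+y_ex_e$ and $1+x_ey_e$, each at its own vertex.

\begin{dfn}\label{dfn:algebra}
Let $\rho_v\in1_vB1_v$ be a product, in any order, of the following \emph{blocks}:
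\begin{itemize}
\item the commutators $aba^{-1}b^{-1}$ or the squares $a^2$ in the standard relation for $\pi_1(M_v)$, so that each surface generator occurs in exactly one block;
\item one block $(1+y_ex_e)^{\pm1}$ for each arrow starting at $v$;
\item one block $(1+x_ey_e)^{\pm1}$ for each arrow ending at $v$.
\end{itemize}
Put $\Gamma=B\langle h_v\rangle$, where $h_v\colon v\to v$ has degree $-1$ and $dh_v=\rho_v-q_v$. Put $\Lambda=H^0\Gamma=B/(\rho_v-q_v)$.
\end{dfn}

When all the $M_v$ are spheres and the two blocks of each arrow have opposite exponents, $\Lambda$ is $\Lambda^q(Q)$ and $\Gamma$ is its dg version from \cite{KS}. Define the \emph{Cartan form} on vectors indexed by the vertices by
\[(\alpha,\beta)=\sum_v\chi(M_v)\alpha_v\beta_v-\sum_{e=v\to w}(\alpha_v\beta_w+\alpha_w\beta_v).\]

\begin{thm}\label{thm:formal}
If the Cartan form is not positive definite, then $\Gamma\to\Lambda$ is a quasi-isomorphism and $\Lambda$ is flat over $k$.
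\end{thm}

The proof ends in Section \ref{sec:conclusion}. We start with two general observations.

\begin{lem}\label{lem:general}
\mbox{}
\begin{enumerate}
\item Let $E$ be a dg algebra over a field, concentrated in degrees $\leq0$, and put $H=H^0E$. Then $H\otimes^L_EH$ has cohomology $H$ in degree $0$ and none in degree $-1$. If $m\geq1$ is least with $H^{-m}E\neq0$, then $H^{-m-1}(H\otimes_E^LH)\cong H^{-m}E$.
\item Let $C$ be a complex of flat modules in degrees $\leq0$ over a noetherian ring $k$. Suppose that $C\otimes\Bbbk$ has no negative cohomology for every residue field $\Bbbk$. Then the same holds for $C\otimes T$ for every module $T$, and $H^0C$ is flat.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), use the triangle $\tau_{\leq-1}E\otimes^L_EH\to H\to H\otimes^L_EH$. The top cohomology of the first term is $H^{-m}E$, in degree $-m$.

For (2), suppose the first assertion fails. Using filtered colimits and prime filtrations, it fails for some $T=k/\mathfrak p$. Take $\mathfrak p$ maximal with this property. For $r\notin\mathfrak p$, the assertion holds for $k/(\mathfrak p,r)$. The long exact sequence then shows that $r$ acts injectively on $H^*(C\otimes k/\mathfrak p)$. So this cohomology embeds in its localization at $\mathfrak p$, which vanishes in negative degrees. This is a contradiction. Flatness follows because $T\mapsto H^0(C\otimes T)=H^0C\otimes T$ is now exact.
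\end{proof}

\begin{lem}\label{lem:B}
The algebra $B$ is flat over $k$ and is quasi-isomorphic to the corresponding dg localization of $A$. If $k$ is a field, the sequence
\[0\to B\otimes_RV\otimes_RB\to B\otimes_RB\to B\to0\]
is exact.
\end{lem}

\begin{proof}
Let $E$ be the semifree dg localization from (D2). It lies in degrees $\leq0$, and $H^0E=B$. Suppose first that $k$ is a field. A dg localization satisfies $E\otimes_A^LE\simeq E$ \cite{BCL}. Hence $B\otimes_E^LB\simeq B\otimes_A^LB$, which is the two-term complex $B\otimes_RV\otimes_RB\to B\otimes_RB$. Lemma \ref{lem:general}(1) shows that $E\simeq B$ and that the sequence is exact. The general case follows from Lemma \ref{lem:general}(2) over $\Z$, by base change.
\end{proof}

Suppose that $\Gamma$ carries an additional weight grading preserved by $d$. Changing the product to $(-1)^{\mathrm{wt}(a)|b|}ab$ makes $\Gamma$ a dg algebra for the sum of degree and weight. We call this a \emph{regrading}. It does not change the underlying complex or the formula for $dh_v$, and it commutes with dg localization.

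\begin{prp}\label{prp:geometric}
Let $P$ be a connected transverse plumbing of closed surfaces, with any brane data. The endomorphism algebra of $\bigoplus L_v$ is quasi-isomorphic to a regrading of an algebra $\Gamma$ with all $q_v=\pm1$. For the standard data, all weights are zero and all $q_v=1$.
\end{prp}

\begin{proof}
Up to homotopy, the punctured surface at $v$ has one $0$-cell, a $1$-cell for each surface generator, a $1$-cell $z_i$ for each puncture, and one $2$-cell. The $2$-cell is attached along the surface relation multiplied by the $z_i^{\pm1}$. The twisting assigns degrees to the surface generators and a sign $q_v$ to the $2$-cell. The $z_i$ have degree zero, since the twisting extends over the removed disks.

Example \ref{exa:points} identifies each $z_i$ with the corresponding $1+y_ex_e$ or $1+x_ey_e$. Removing the shifts of the objects gives $x_e$ and $y_e$ opposite degrees. It changes $y_ex_e$ and $x_ey_e$ by the same sign, which we absorb into $y_e$. Finally, Lemma \ref{lem:B} replaces the dg localization by $B$.
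\end{proof}

\subsection{Finite-dimensional projective modules}\label{sec:projective}

In this subsection and the next, $k$ is a field. Let $\partial\colon B\to B\otimes_RV\otimes_RB$ be the $R$-linear derivation with $\partial f=1\otimes f\otimes1$ for each generator $f$.

By Lemma \ref{lem:B}, and since $\Gamma$ is free over $B$, the kernel of the multiplication $\Gamma\otimes_R\Gamma\to\Gamma$ is the free graded bimodule on the $\partial f$ and $\partial h_v$. This gives a semifree resolution of the diagonal bimodule. Therefore $\Lambda\otimes^L_\Gamma\Lambda$ is the complex
\[C_\bullet\colon\quad \Lambda\otimes_R\Lambda\xrightarrow{\ \delta\ }\Lambda\otimes_RV\otimes_R\Lambda\longrightarrow\Lambda\otimes_R\Lambda,\qquad\delta(1_v\otimes1_v)=\partial\rho_v.\]
For spheres, this is the complex of \cite{CBS} used in \cite{KS}. Put $J=\ker\delta$. By Lemma \ref{lem:general}(1), the sequence
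\begin{equation}\label{eq:resolution}
0\to J\to C_2\to C_1\to C_0\to\Lambda\to0
\end{equation}
is exact, and $\Gamma\to\Lambda$ is a quasi-isomorphism if and only if $J=0$. The modules $\Lambda,C_0,C_1,C_2$ are projective on the right. Hence \eqref{eq:resolution} splits as a sequence of right modules.

For a right $\Lambda$-module $U$ and a left $\Lambda$-module $X$, write $\delta_{U,X}=U\otimes_\Lambda\delta\otimes_\Lambda X$. Its domain is $U\otimes_RX=\bigoplus_vU1_v\otimes1_vX$. The \emph{right support} of $\xi=\sum\xi_v$ in this space is $\bigoplus W_v$, where $W_v\subset1_vX$ is the smallest subspace with $\xi_v\in U1_v\otimes W_v$. The \emph{left support} is defined symmetrically. The two supports have the same finite dimension.

\begin{lem}\label{lem:support}
If $\delta_{U,X}(\xi)=0$, then both supports of $\xi$ are submodules.
\end{lem}

\begin{proof}
We treat the right support. The other case follows by passing to the opposite algebra, which has the same form.

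Write $(u\otimes u')\cdot(l\otimes r)=ul\otimes ru'$. If a tensor $\zeta$ has right support $W$, then the right support of $\zeta\cdot(l\otimes r)$ lies in $rW$, with equality when $l$ is invertible.

For each block $\gamma$, write $\rho_v=l\gamma r$ and put $\xi_\gamma=\xi_v\cdot(l\otimes r)$. Its right support is $W_\gamma=rW_v$. By the Leibniz rule, $\delta_{U,X}(\xi)$ is the sum over all blocks of $\xi_\gamma$ applied to $\partial\gamma$. We set the coefficient of each generator equal to zero.

\emph{Squares.} For $\gamma=a^2$, the coefficient of $\partial a$ gives $\xi_\gamma\cdot(1\otimes a)=-\xi_\gamma\cdot(a\otimes1)$. Hence $aW_\gamma=W_\gamma$.

\emph{Commutators.} For $\gamma=aba^{-1}b^{-1}$, the coefficients of $\partial b$ and $\partial a$ give
\begin{align*}
\xi_\gamma\cdot(a\otimes a^{-1}b^{-1})&=\xi_\gamma\cdot(\gamma\otimes b^{-1}),\\
\xi_\gamma\cdot(1\otimes ba^{-1}b^{-1})&=\xi_\gamma\cdot(aba^{-1}\otimes a^{-1}b^{-1}).
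\end{align*}
The first equation shows that $b^{-1}W_\gamma$ is stable under $a$. The second then shows that it is stable under $b$. So it equals $W_\gamma$, which is therefore stable under both.

\emph{Arrows.} Let $\gamma=g^{\pm1}$ and $\gamma'=(g')^{\pm1}$ be the two blocks of an arrow, where $g=1+yx$ and $g'=1+xy$. Put $\zeta=\xi_\gamma$ if the exponent is $+1$, and $\zeta=-\xi_\gamma\cdot(g^{-1}\otimes g^{-1})$ otherwise. Its right support $W$ is $W_\gamma$ or $g^{-1}W_\gamma$, respectively. Define $\zeta'$ and $W'$ from $\gamma'$ in the same way. The coefficients of $\partial y$ and $\partial x$ give
\[\zeta\cdot(1\otimes x)=-\zeta'\cdot(x\otimes1),\qquad\zeta'\cdot(1\otimes y)=-\zeta\cdot(y\otimes1).\]
Thus $xW\subset W'$ and $yW'\subset W$. It follows that $gW\subset W$ and $g'W'\subset W'$, with equality by finite-dimensionality. Hence $W=W_\gamma$ and $W'=W_{\gamma'}$.

In every case $\gamma W_\gamma=W_\gamma$. The rightmost block of $\rho_v$ has $W_\gamma=W_v$. The block immediately to the left of $\gamma$ has support $\gamma W_\gamma$. By induction, $W_\gamma=W_v$ for all blocks at $v$. The three cases now show that $\bigoplus W_v$ is stable under the generators and the adjoined inverses.
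\end{proof}

\begin{prp}\label{prp:projective}
If $J\neq0$, there is a nonzero idempotent $\theta\in\Lambda$ such that $\Lambda\theta$ is finite-dimensional.
\end{prp}

\begin{proof}
Let $I\subset\Lambda$ be the sum of the right supports of the elements of $J$. By Lemma \ref{lem:support} with $U=X=\Lambda$, it is a nonzero sum of finite-dimensional left ideals. It is also a right ideal, since $J$ is a right submodule of $C_2$.

We have $J\subset\Lambda\otimes_RI=C_2I$. Applying a right-linear retraction $C_2\to J$ gives $J=JI$. Hence $J\subset C_2I^2=\Lambda\otimes_RI^2$. By the definition of $I$, this means that $I=I^2$.

In particular, $I$ acts nontrivially on some finite-dimensional left ideal. Its image in the endomorphisms of that ideal is a nonzero finite-dimensional algebra equal to its own square. Such an algebra is not nilpotent, and so it contains an element which is not nilpotent. Thus some $t\in I$ is not nilpotent. As $\Lambda t$ is finite-dimensional, $t$ is algebraic over $k$. Therefore $tk[t]$ contains a nonzero idempotent $\theta$, and $\Lambda\theta\subset\Lambda t$.
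\end{proof}

\subsection{Positivity of the Cartan form}

For finite-dimensional left modules $X$ and $Y$, write $(X,Y)$ for the Cartan form of their dimension vectors. This is the Euler characteristic of $Y^*\otimes_\Lambda C_\bullet\otimes_\Lambda X$. Since \eqref{eq:resolution} splits on the right, $C_\bullet\otimes_\Lambda X$ is the beginning of a projective resolution of $X$. So the middle homology is $\operatorname{Tor}_1^\Lambda(Y^*,X)$. If $X$ is projective, we obtain
\begin{equation}\label{eq:euler}
(X,Y)=\dim\Hom(X,Y)+\dim\ker\delta_{Y^*,X}\geq0.
\end{equation}

Let $\varepsilon_v$ be the basis vector at $v$. When all $q_v=1$, each $\varepsilon_v$ is the dimension vector of a module, and \eqref{eq:euler} gives $(\alpha,\varepsilon_v)\geq0$ for the dimension vector $\alpha$ of $X$. For other parameters we need two more lemmas.

The first is the middle convolution of \cite{CBS}, extended to our setting. We prove it using the triangular factorization of Killing and Coxeter; compare \cite{Boa}.

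\begin{lem}\label{lem:reflection}
Suppose that $M_v$ is a sphere, $Q$ has no loop at $v$, and $q_v\neq1$. Then there is an algebra $\Lambda'$ as in Definition \ref{dfn:algebra}, with the same underlying graph and surfaces, and an equivalence from $\Lambda$-modules to $\Lambda'$-modules. It preserves finite-dimensionality and sends a dimension vector $\alpha$ to $\alpha-(\alpha,\varepsilon_v)\varepsilon_v$.
\end{lem}

\begin{proof}
The substitution $y\mapsto-y(1+xy)^{-1}$ is an automorphism of $B$ which inverts both $1+yx$ and $1+xy$. Exchanging the names $x$ and $y$ reverses an arrow. We may therefore assume that the arrows at $v$ are $x_i\colon v\to w_i$, and that $\rho_v=(1+y_1x_1)\cdots(1+y_rx_r)$.

For a module $X$, put $X_\oplus=\bigoplus_iX_{w_i}$. Assemble the $x_i$ and $y_i$ into maps $\mathbf x\colon X_v\to X_\oplus$ and $\mathbf y\colon X_\oplus\to X_v$. Write uniquely $\mathbf{xy}=T_--T_+$, where $T_-$ is block lower triangular and $T_+$ is block upper triangular with identity diagonal. The diagonal blocks of $T_-$ are the $1+x_iy_i$. Expanding $T_+^{-1}$ as a finite geometric series gives
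\[\mathbf yT_+^{-1}\mathbf x=\rho_v-1=q_v-1,\qquad \Theta:=T_-T_+^{-1}=1+\mathbf{xy}T_+^{-1}.\]
Since $q_v\neq1$, it follows that $(\Theta-1)(\Theta-q_v)=0$ and that $\mathbf x$ identifies $X_v$ with $\ker(\Theta-q_v)$.

Conversely, take triangular matrices $T_\pm$ of this shape, with the diagonal blocks of $T_-$ invertible and $(\Theta-1)(\Theta-q_v)=0$. Put $X_v=\ker(\Theta-q_v)$, let $\mathbf x$ be the inclusion, and put $\mathbf y=(\Theta-1)T_+$. Then $\mathbf{xy}=T_--T_+$, and the relation at $v$ holds. These constructions are functorial and mutually inverse. The relations at the other vertices involve the $x_i,y_i$ only through the diagonal blocks of $T_-$.

Now replace $T_-$ by $q_v^{-1}T_-$. This is an equivalence to the modules for new parameters: $q_v$ is inverted, and each $q_{w_i}$ is multiplied by a power of $q_v$. It leaves $X_w$ unchanged for $w\neq v$, and replaces $X_v$ by the complementary eigenspace $\ker(\Theta-1)$. That space has dimension $\sum_i\alpha_{w_i}-\alpha_v=\alpha_v-(\alpha,\varepsilon_v)$.
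\end{proof}

\begin{lem}\label{lem:finite}
Let $k$ be a finite field.
\begin{enumerate}
\item If a vertex $v$ does not satisfy the hypotheses of Lemma \ref{lem:reflection}, there is a nonzero finite-dimensional module supported at $v$.
\item There are only finitely many isomorphism classes of indecomposable finite-dimensional projective $\Lambda$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we may pass to a finite extension of $k$ and then restrict scalars. Let all surface generators act by $1$ and all $x_e,y_e$ by $0$, except as follows. If $q_v=1$, no change is needed. If there is a block $a^2$, let $a$ be a square root of $q_v$.

Any $\omega\in k^\times$ is a root of unity, so there are invertible matrices $G,H$ with $GHG^{-1}=\omega H$, namely the clock and shift matrices. With $\omega=q_v$, they handle a commutator block.

For a loop of $Q$ whose two blocks have opposite exponents, take $x=G$ and $y=(H-1)G^{-1}$. Then $1+yx=H$ and $1+xy=\omega H$, and we choose $\omega=q_v^{\pm1}$. If the exponents agree, take $x=1$ and let $1+y$ be a square root of $q_v^{\pm1}$.

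For (2), recall that an indecomposable finite-dimensional projective has a simple top, which determines it. Since $\Lambda$ is finitely generated and $k$ is finite, there are finitely many modules of each dimension. If (2) fails, we can therefore choose indecomposable finite-dimensional projectives $X_1,X_2,\dots$, with tops $Y_1,Y_2,\dots$, such that $\dim Y_j>\dim X_i$ for $j>i$.

Let $j>i$. Then $\Hom(X_i,Y_j)=0$. Also $\ker\delta_{Y_j^*,X_i}=0$: by Lemma \ref{lem:support}, a nonzero element would have left support $Y_j^*$, and a right support of the same dimension inside $X_i$. So \eqref{eq:euler} gives $(X_i,Y_j)=0$, whereas $(X_i,Y_i)>0$. The dimension vectors of the $X_i$ are thus linearly independent. This is impossible, since $Q$ is finite.
\end{proof}

\begin{prp}\label{prp:positive}
Suppose that $\Lambda$ has a nonzero idempotent $\theta$ with $\Lambda\theta$ finite-dimensional. Then the Cartan form is positive definite.
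\end{prp}

\begin{proof}
We first reduce to a finite field. Choose a finite spanning set of $\Lambda\theta$ containing $\theta$. Finitely many equations express that $\theta$ is idempotent, that the spanning elements are fixed by right multiplication by $\theta$, and that their span is stable under a finite set of algebra generators.

These elements and equations are defined over a finitely generated subring $k_0\subset k$ containing the $q_v^{\pm1}$. Then $\Lambda_{k_0}\theta$ is a finite $k_0$-module. It is nonzero at the generic point, and hence at every point. Reducing modulo a maximal ideal gives a nonzero finite-dimensional projective module over a finite field.

Assume now that $k$ is finite. There are finitely many algebras as in Definition \ref{dfn:algebra} with the given underlying graph and surfaces. By Lemma \ref{lem:finite}(2), among the indecomposable finite-dimensional projectives over all of them there is one, $X$, of maximal dimension. Let $\alpha$ be its dimension vector.

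We claim that $(\alpha,\varepsilon_v)\geq0$ for every $v$. If Lemma \ref{lem:reflection} applies at $v$, this follows from maximality. Otherwise it follows from Lemma \ref{lem:finite}(1) and \eqref{eq:euler}. Taking $Y=X$ in \eqref{eq:euler} also gives $(\alpha,\alpha)>0$.

A vertex outside the support of $\alpha$ and adjacent to it would have $(\alpha,\varepsilon_v)<0$. Since $Q$ is connected, all $\alpha_v$ are positive. For any real vector $\beta$, we have the standard identity
\[(\beta,\beta)=\sum_v\frac{\beta_v^2}{\alpha_v}(\alpha,\varepsilon_v)+\sum_{e=v\to w}\alpha_v\alpha_w\Big(\frac{\beta_v}{\alpha_v}-\frac{\beta_w}{\alpha_w}\Big)^2.\]
All terms are nonnegative. If the sum vanishes, then $\beta$ is a multiple of $\alpha$, and $(\alpha,\alpha)>0$ forces $\beta=0$.
\end{proof}

\subsection{Formality in dimension four}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
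Over a field, Propositions \ref{prp:projective} and \ref{prp:positive} give $J=0$, so $\Gamma\to\Lambda$ is a quasi-isomorphism. Over $\Z[q_v^{\pm1}]$, the terms of $\Gamma$ are flat by Lemma \ref{lem:B}, so Lemma \ref{lem:general}(2) applies. The theorem for any $k$ follows by base change.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KS}]
For spheres, the Cartan form is positive definite exactly when $Q$ is Dynkin. Formality and flatness are therefore cases of Theorem \ref{thm:formal}. The dg algebra is $2$-Calabi--Yau for every $Q$ and $q$ by \cite{BCS}, and hence so is $\Lambda^q(Q)$.
\end{proof}

\begin{thm}\label{thm:four}
Part \textup{(1)} of Theorem \ref{thm:intro-formal} holds.
\end{thm}

\begin{proof}
Suppose that the Cartan form is positive definite. Then $Q$ has no loops, and each $M_v$ is $S^2$ or $\mathbb{RP}^2$. If all are spheres, $Q$ is an $ADE$ tree.

Otherwise there is exactly one projective plane, since the sum of the $\varepsilon_v$ along a shortest path joining two of them has nonpositive square. Suppose $Q$ is not a chain starting at this plane. Follow the chain from the plane to the first vertex from which at least two further edges leave. Assign the value $2$ to the vertices passed, including that one, and the value $1$ to the other endpoints of two such edges. The resulting vector has nonpositive square, which is a contradiction.

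So the form is not positive definite outside the excluded cases. There, Theorem \ref{thm:formal} and Proposition \ref{prp:geometric} give the result.

It remains to treat the excluded cases, with $k=\mathbb Q$ and $q=1$. For an $ADE$ tree, $\Lambda$ is isomorphic to the ordinary preprojective algebra \cite{Kap}, which is finite-dimensional and self-injective. If $J=0$, then \eqref{eq:resolution} shows that $\Lambda$ has finite global dimension, so it is semisimple. This forces $Q=A_1$. But in that case $\Gamma=\mathbb Q[h]$ with zero differential.

For a chain of $m$ vertices ending in $\mathbb{RP}^2$, grade $\Gamma$ by $\Z/2$ with only the surface generator odd. In the associated double cover, use one lift of that generator to identify the two lifts of its vertex. Then cancel the other lift against one of the two relations there. The result is the dg algebra of the $A_{2m-1}$ plumbing of spheres. The morphism complexes of the cover are homogeneous summands of $\Gamma$, so $\Gamma$ again has negative cohomology.
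\end{proof}

\subsection{Higher dimensions}

For $n\geq3$ the relation is additive, and a filtration reduces the computation to the quiver. We keep the notation of \eqref{eq:transverse}. Let $E$ be the direct sum of the endomorphism dg algebras of a point in the categories $\Omega^\tau(M_v\setminus\mathrm{pt})$.

\begin{thm}\label{thm:higher}
Let $k$ be a field, let $n\geq3$, and let $Q$ be connected and not Dynkin. For any brane data,
\[\bigoplus_{v,w}HW^*(L_v,L_w)\cong H^*(E)\langle x_e,y_e\rangle\big/\big([\eta_v]+\mu_v\big).\]
\end{thm}

\begin{proof}
Put $G=R\langle x_e,y_e,h_v\rangle$ with $dh_v=\mu_v$, and $\Pi=R\langle x_e,y_e\rangle/(\mu_v)$. Then $G\to\Pi$ is a quasi-isomorphism. This is a signed form of the Koszulity of non-Dynkin preprojective algebras \cite{EE}, and it also follows from our argument.

To see this, regrade so that $x_e,y_e$ have degree zero, and replace $B$ by the path algebra and $\rho_v-q_v$ by $\mu_v$. In Lemma \ref{lem:support}, only the arrow case occurs, with $\zeta$ and $\zeta'$ equal to components of $\xi$ up to sign. Proposition \ref{prp:projective} is unchanged. Every $\varepsilon_v$ is the dimension vector of a module, so \eqref{eq:euler} and the last paragraph of the proof of Proposition \ref{prp:positive} apply directly, with $\chi(M_v)$ replaced by $2$.

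Now filter $E\langle x_e,y_e,h_v\rangle$ by length, where $E$ has length $0$, the $x_e,y_e$ have length $1$, and the $h_v$ have length $2$. This increasing filtration is exhaustive and bounded below. The associated graded dg algebra is the free product $E*_RG$, whose cohomology is $H^*(E)*_R\Pi$. That algebra is generated by classes which lift to cycles, so the spectral sequence degenerates.

Let $H'$ be the quotient algebra in the statement. It maps to the wrapped Floer cohomology $H$, and we have maps
\[H^*(E)*_R\Pi\twoheadrightarrow\operatorname{gr}H'\to\operatorname{gr}H\cong H^*(E)*_R\Pi\]
whose composite is the identity. Hence $H'\to H$ is an isomorphism.
\end{proof}

\end{document}
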